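\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
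\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bl}{Bl}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}

\title[$\A^1$-homotopy types and uniruled varieties]{$\A^1$-homotopy types and characterisation of uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth proper variety which is not separably uniruled is determined up to isomorphism by its $\A^1$-homotopy type, in any dimension and over any field. This solves the classification problem of Asok and Morel for all such varieties. Over $\mathbb{C}$ the hypothesis is optimal: every uniruled variety of dimension at least two has blow-ups that move in families of arbitrary dimension within one $\A^1$-homotopy type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of an algebraic variety is remembered by its homotopy type? The topological space of complex points remembers little, since its homotopy type is constant in smooth proper families. The $\A^1$-homotopy type of Morel and Voevodsky \cite{mv} is a finer invariant. It determines the Chow ring, the algebraic $K$-theory and, over $\mathbb{C}$, the topological homotopy type. Asok and Morel \cite{am} posed the problem of classifying, up to isomorphism, the smooth proper varieties of a given $\A^1$-homotopy type. They introduced $\A^1$-$h$-cobordisms as a way of moving between such varieties. In this article we solve their problem for every variety that is not covered by rational curves.

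Let $k$ be a field. We write $Sm/k$ for the category of smooth separated $k$-schemes of finite type, and call its connected non-empty objects smooth varieties. The $\A^1$-homotopy category is denoted by $\HH(k)$ and its mapping spaces by $\Map(-,-)$ (see Appendix \ref{app}). Two smooth varieties are $\A^1$-weakly equivalent if they are isomorphic in $\HH(k)$. An $\A^1$-$h$-cobordism is a proper surjective morphism $W\to\A^1$, with $W\in Sm/k$, such that the fibres $W_0$ and $W_1$ are smooth and their inclusions in $W$ are $\A^1$-weak equivalences \cite[\S 3.1]{am}. It is trivial if $W\cong W_0\times\A^1$ over $\A^1$.

\subsection{$\A^1$-weakly equivalent smooth varieties}
In topology, asphericity is the basic source of rigidity. For example, Farrell and Jones proved that a homotopy equivalence from a closed manifold to a closed non-positively curved manifold of dimension at least five is homotopic to a homeomorphism \cite{fj}.

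On the algebraic side, the corresponding statement is known for $\A^1$-rigid varieties, that is, for varieties which receive no non-constant morphism from an affine line over any field \cite[Lemma 2.1.9]{am}. Such a variety is its own $\A^1$-localisation. A single rational curve on a proper variety destroys this property, so the argument does not apply to a projective K3 surface, a quintic threefold, or the blow-up of an abelian surface at a point. Other known classification results concern particular varieties with many rational curves. They include the rational surfaces \cite{am}, the $\PP^1$-bundles over $\PP^2$ \cite{akw}, the affine plane \cite{cr}, the punctured plane \cite{cr2}, and the affine surfaces with an $\A^1$-fibration having reduced fibres \cite{cmr}.

We show that rational curves do no harm unless they cover the variety. The notions of uniruledness are recalled in Definition \ref{def:uniruled}. For a proper variety, separably $\A^1$-uniruled means the same as separably uniruled.

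\begin{theorem}\label{rigidity}
Let $k$ be any field and let $X$ be a smooth variety which is not separably $\A^1$-uniruled. Let $Y$ be a smooth variety. Assume that $\dim Y=\dim X$, or that $X$ and $Y$ are both proper. Then every isomorphism $Y\to X$ in $\HH(k)$ is induced by a unique isomorphism of varieties.
\end{theorem}

Thus a smooth projective variety of non-negative Kodaira dimension is the only smooth proper variety in its $\A^1$-homotopy type. Our second result shows that the theorem cannot be extended to any further birational class of dimension at least two.

\begin{theorem}\label{characterisation}
Let $k$ be an uncountable algebraically closed field of characteristic zero, and let $X$ be a smooth projective variety of dimension at least two. The following are equivalent.
\begin{enumerate}
\item $X$ is not uniruled.
\item If $X'$ is a smooth projective variety birational to $X$, then every smooth proper variety $\A^1$-weakly equivalent to $X'$ is isomorphic to $X'$.
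\item Every $\A^1$-$h$-cobordism $W\to\A^1$ with $W_0$ birational to $X$ is trivial.
\item For every \'etale morphism $u:U\to X$ from a smooth variety, the component of $u$ in $\Map(U,X)$ is contractible.
\end{enumerate}
\end{theorem}

Condition (4) says that $X$ is aspherical at its generic point. In this sense the non-uniruled varieties are the aspherical manifolds of $\A^1$-homotopy theory.

We do not classify the varieties in a uniruled homotopy type. We do show that part of the rigidity survives for every smooth projective variety.

\begin{theorem}\label{mrc intro}
Let $k$ be algebraically closed of characteristic zero. If two smooth projective varieties are $\A^1$-weakly equivalent, then the bases of their maximal rationally connected fibrations are birational. Over a common dense open subset $B$ of the bases, the two fibrations are isomorphic in $\HH(B)$.
\end{theorem}

The proofs use the universal $\A^1$-invariant quotient $\cL(X)$ of Balwe, Hogadi and Sawant \cite{bhs}. We show that a separably dominant morphism to a variety $X$ as in Theorem \ref{rigidity} is identified in $\cL(X)$ with no other morphism. A morphism to $X$ in $\HH(k)$ is represented in $\cL(X)$, locally for the Nisnevich topology, by morphisms of schemes. If one of these is separably dominant, they must agree on overlaps, and so they glue.

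The method of passing from the ghost homotopies of \cite{bhs} to families of affine lines was used for non-uniruled proper surfaces in \cite[\S 3]{bhs}. Choudhury and Roy used it to find affine lines on $\A^1$-connected varieties \cite[\S 4]{cr}, \cite{cr2}; see also \cite[\S 4]{cmr}. Proposition \ref{faithful} is a form of this method in which the object followed is a dominant morphism. For proper varieties, the weaker conclusion that $X$ and $Y$ in Theorem \ref{rigidity} are birational can also be deduced from the relation between $\pi_0^{\A^1}$ and $R$-equivalence \cite{am,ks}. The $h$-cobordisms used for Theorem \ref{characterisation} are obtained by blowing up a moving point, an idea due to Asok and Morel \cite[\S 3.1]{am}. We show that it works on a suitable model of every uniruled variety, including those which are not ruled.

\subsection{Organization of the article}
Section \ref{sec:first} recalls the sheaf $\cL(X)$ and describes the fibres of the map from the $\A^1$-localisation of $X$ to $\cL(X)$. Section \ref{sec:dominant} contains the main technical statement, Proposition \ref{faithful}. In Section \ref{sec:rigidity} we compute the dominant components of mapping spaces, and prove Theorem \ref{rigidity} and an $h$-cobordism theorem. Theorem \ref{mrc intro} is proved in Section \ref{sec:mrc} and Theorem \ref{characterisation} in Section \ref{sec:char}. The field $k$ is arbitrary up to the end of Section \ref{sec:rigidity}.

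\section{First properties of $\cL(X)$}\label{sec:first}

In this section we attach morphisms of schemes to a morphism in $\HH(k)$, and we measure the information lost in doing so. All sheaves are Nisnevich sheaves. A sheaf $\cQ$ is $\A^1$-invariant if $\cQ(U)\to\cQ(U\times\A^1)$ is bijective for all $U$.

\begin{definition}[{\cite[Definition 2.9]{bhs}}]
For a sheaf of sets $\cF$ on $Sm/k$, let $\cS(\cF)$ be the sheafification of $U\mapsto\cF(U)/\!\sim$. Here $\sim$ is the equivalence relation generated by $H(0)\sim H(1)$ for $H\in\cF(U\times\A^1)$. Put $\cS^0(\cF)=\cF$, $\cS^{n+1}(\cF)=\cS(\cS^n(\cF))$ and
\[
\cL(\cF)=\varinjlim_n\cS^n(\cF).
\]
\end{definition}

\begin{remark}\label{properties}
Let $X\in Sm/k$.
\begin{enumerate}
\item The maps $X\to\cS^n(X)$ and $X\to\cL(X)$ are epimorphisms of sheaves.
\item Filtered colimits of Nisnevich sheaves are computed on sections. Hence $\cL(X)(U)=\varinjlim\cS^n(X)(U)$.
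\item The sheaf $\cL(X)$ is $\A^1$-invariant, and every morphism from $X$ to an $\A^1$-invariant sheaf factors uniquely through it \cite[Theorem 2.13, Remark 2.15]{bhs}.
\item If $\cQ$ is an $\A^1$-invariant sheaf of sets, then $\Hom_{\HH(k)}(Y,\cQ)=\cQ(Y)$. So a morphism $f:Y\to X$ in $\HH(k)$ has a class $[f]\in\cL(X)(Y)$. By (3) it induces $\cL(f):\cL(Y)\to\cL(X)$, and $[f\circ g]=\cL(f)([g])$.
\end{enumerate}
\end{remark}

\begin{definition}
Let $X,Y\in Sm/k$ and let $f:Y\to X$ be a morphism in $\HH(k)$. A \emph{local representative} of $f$ is a Nisnevich covering $p:V\to Y$ together with a morphism of schemes $v:V\to X$ such that $[v]=p^*[f]$ in $\cL(X)(V)$.
\end{definition}

Local representatives exist by Remark \ref{properties}(1).

\begin{lemma}\label{inverse}
Let $f:Y\to X$ be an isomorphism in $\HH(k)$. Let $(p:V\to Y,\ v)$ and $(q:W\to X,\ w)$ be local representatives of $f$ and $f^{-1}$. Put $T=W\times_{w,Y,p}V$, with projections $a:T\to W$ and $b:T\to V$. Then $a$ and $qa$ are Nisnevich coverings, and $[vb]=[qa]$ in $\cL(X)(T)$.
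\end{lemma}

\begin{proof}
The morphism $a$ is a base change of $p$, which gives the first assertion. Since $pb=wa$, we have
\[
[vb]=(pb)^*[f]=\cL(f)([wa])=\cL(f)\big((qa)^*[f^{-1}]\big)=(qa)^*[\id_X]=[qa].\qedhere
\]
\end{proof}

For $B\in Sm/k$ and a presheaf $\cF$ on $Sm/k$, write $\cF|_B$ for the restriction of $\cF$ to the category $Sm/B$ of smooth $B$-schemes. We denote the motivic localisation functors over $k$ and over $B$ by $L$ and $L_B$.

\begin{lemma}\label{fibre}
Let $X,B\in Sm/k$, and let $X\to\cQ$ be a morphism to an $\A^1$-invariant sheaf of sets. For any subsheaf $\cQ'\subset\cQ|_B$ there is an equivalence
\[
L_B\big(X|_B\times_{\cQ|_B}\cQ'\big)\simeq (LX)|_B\times_{\cQ|_B}\cQ'.
\]
\end{lemma}

\begin{proof}
A section of $\cQ'$ over $U\times\A^1$ is the pull-back of its restriction to $U\times\{0\}$, because this holds in $\cQ$. Thus $\cQ'$ is $\A^1$-invariant, and Lemma \ref{localisation} applies.
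\end{proof}

\section{Dominant morphisms and affine lines}\label{sec:dominant}

The aim of this section is to show that a dominant morphism to a non-uniruled variety cannot be moved by a homotopy in any of the sheaves $\cS^n(X)$.

A rational map of smooth varieties is \emph{separably dominant} if it is smooth at some point. In characteristic zero this just means dominant. We use the following fact repeatedly.

\begin{lemma}\label{smooth}
Let $a:T\to V$ and $c:V\to Z$ be morphisms in $Sm/k$. If $ca$ is smooth at $t$, then $c$ is smooth at $a(t)$.
\end{lemma}

\begin{proof}
A morphism of smooth $k$-schemes is smooth at a point if and only if the pull-back of differentials is injective on the fibres at that point. The pull-back by $ca$ factors through the pull-back by $c$.
\end{proof}

\begin{definition}\label{def:uniruled}
A smooth variety $Z$ is \emph{separably uniruled} if there are a smooth variety $U$ and a separably dominant rational map $h:U\times\A^1\dashrightarrow Z$ which does not factor through the projection to $U$. It is \emph{separably $\A^1$-uniruled} if $h$ can be chosen to be a morphism. In characteristic zero we omit the word separably.
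\end{definition}

\begin{remark}
If $Z$ is proper the two notions agree, since $h$ becomes a morphism after shrinking $U$. Over an algebraically closed field they are the usual notions \cite[IV.1]{kollar}. Indeed, if $h$ depends on the coordinate $t$ only through $t^p$, where $p$ is the characteristic, one replaces $t^p$ by $t$. Once $\partial h/\partial t\neq0$, one cuts $U$ down to make $h$ generically \'etale. In particular, a smooth projective variety of non-negative Kodaira dimension is not separably uniruled \cite[IV.1.11]{kollar}.
\end{remark}

We treat two situations at once. The first is used for Theorem \ref{rigidity} and the second for Theorem \ref{mrc intro}.

\begin{condition}\label{cond}
Let $X$ and $Z$ be smooth varieties, $X^\circ\subset X$ a dense open subset and $\pi:X^\circ\to Z$ a proper morphism. We assume one of the following.
\begin{enumerate}
\item[(A)] $X=X^\circ=Z$, $\pi=\id$, and $Z$ is not separably $\A^1$-uniruled.
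\item[(B)] $Z$ is not separably uniruled.
\end{enumerate}
\end{condition}

Condition \ref{cond} is in force for the rest of this section.

\begin{lemma}\label{closed}
Let $\phi:V\to X$ and $z:V\to Z$ be morphisms in $Sm/k$. Suppose that $\phi$ maps a dense open subset of $V$ into $X^\circ$, and that $\pi\phi=z$ on this subset. Then $\phi(V)\subset X^\circ$ and $\pi\phi=z$.
\end{lemma}

\begin{proof}
Since $\pi$ is proper, its graph is closed in $X\times Z$. The morphism $(\phi,z)$ maps a dense open subset of the reduced scheme $V$ into this graph, so it factors through the graph.
\end{proof}

\begin{definition}
A morphism $u:U\to X$ from a smooth variety is \emph{$\pi$-dominant} if $u^{-1}(X^\circ)\neq\emptyset$ and the rational map $\pi u$ is separably dominant. We write $u\approx v$ if $u$ and $v$ are both $\pi$-dominant and $\pi u=\pi v$ as rational maps.

A quotient sheaf $\cF$ of $X$ is \emph{faithful} if the following holds for every smooth variety $U$. Whenever $u,v:U\to X$ have the same image in $\cF(U)$ and $u$ is $\pi$-dominant, we have $u\approx v$.
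\end{definition}

In case (A), the relation $u\approx v$ implies $u=v$. In both cases, $\pi$-dominance and the relation $\approx$ can be checked after composing with a smooth morphism $U'\to U$ of smooth varieties.

\begin{lemma}\label{glue}
Let $\cF$ be a faithful quotient of $X$, let $T$ be a smooth variety and let $\sigma\in\cF(T)$. Let $p:V\to T$ be a Nisnevich covering and $\phi:V\to X$ a lift of $p^*\sigma$. Suppose that $\phi$ is $\pi$-dominant on one connected component of $V$. Then it is $\pi$-dominant on every component. Moreover, with $V^\circ=\phi^{-1}(X^\circ)$, there is a separably dominant morphism $h:p(V^\circ)\to Z$ such that $\pi\phi=hp$ on $V^\circ$.
\end{lemma}

\begin{proof}
Let $p_1,p_2:V\times_TV\to V$ be the projections. The morphisms $\phi p_1$ and $\phi p_2$ have the same image in $\cF$. Let $V_0$ be a component on which $\phi$ is $\pi$-dominant, and let $V_j$ be any component. As $T$ is irreducible, $V_0\times_TV_j$ is non-empty, and it is \'etale over both factors. On each of its components $\phi p_1$ is $\pi$-dominant, hence so is $\phi p_2$ by faithfulness. Therefore $\phi$ is $\pi$-dominant on $V_j$.

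By faithfulness again, $\phi p_1\approx\phi p_2$ on every component of $V\times_TV$. So the morphisms $\pi\phi p_1$ and $\pi\phi p_2$ agree on a dense open subset of $V^\circ\times_TV^\circ$, and hence on all of it. \'Etale descent gives $h$, which is separably dominant by Lemma \ref{smooth}.
\end{proof}

\begin{proposition}\label{faithful}
The sheaves $\cS^n(X)$, for $n\geq0$, and $\cL(X)$ are faithful quotients of $X$.
\end{proposition}

\begin{proof}
By Remark \ref{properties}(2) it suffices to treat $\cS^n(X)$. The case $n=0$ is trivial. Assume that $\cF=\cS^n(X)$ is faithful. Let $u,v:U\to X$ have the same image in $\cS(\cF)(U)$, with $u$ being $\pi$-dominant. We are free to replace $U$ by any smooth variety \'etale over it.

After such a replacement, the images of $u$ and $v$ in $\cF(U)$ are joined by a finite chain of homotopies in $\cF(U\times\A^1)$. After another one, all the end points of these homotopies lift to $X(U)$. A homotopy can be reversed by $t\mapsto1-t$. By induction along the chain, we may therefore assume that there is a single $H\in\cF(U\times\A^1)$ such that $H(0)$ and $H(1)$ are the images of $u$ and $v$.

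Choose a Nisnevich covering $p:V\to U\times\A^1$ and a lift $\phi$ of $p^*H$:
\[
\begin{tikzcd}
V \ar[r,"\phi"] \ar[d,"p"'] & X \ar[d]\\
U\times\A^1 \ar[r,"H"] & \cF .
\end{tikzcd}
\]
Replacing $U$ once more, and $V$ by its base change, we may assume that $u(U)\subset X^\circ$ and that the sections $t=0$ and $t=1$ lift to morphisms $s_0,s_1:U\to V$.

The morphisms $u$ and $\phi s_0$ have the same image in $\cF$, so $\phi s_0\approx u$. By Lemma \ref{smooth}, $\phi$ is $\pi$-dominant on the component of $V$ containing $s_0(U)$. Lemma \ref{glue} gives a separably dominant rational map
\[
h:U\times\A^1\dashrightarrow Z\qquad\text{with}\qquad \pi\phi=hp.
\]
In case (A) we have $V^\circ=V$, so $h$ is a morphism. In either case, Condition \ref{cond} forces $h$ to factor through the projection $\pr:U\times\A^1\to U$.

Since $\phi s_0\approx u$, the map $h$ is defined at the generic point of $U\times\{0\}$, and its restriction there is $\pi u$. Hence $h=\pi u\circ\pr$. By Lemma \ref{closed}, $\phi(V)\subset X^\circ$ and $\pi\phi=\pi u\circ\pr\circ p$ on the whole of $V$. In particular $\phi s_1\approx u$. Finally $\phi s_1$ and $v$ have the same image in $\cF$, so $v\approx\phi s_1\approx u$.
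\end{proof}

\section{Rigidity of non-uniruled varieties}\label{sec:rigidity}

In this section we apply Proposition \ref{faithful} in case (A). We first determine the dominant part of the space of maps to a variety which is not separably $\A^1$-uniruled.

\begin{theorem}\label{mapping}
Let $U$ and $Z$ be smooth varieties, with $Z$ not separably $\A^1$-uniruled. Let $f:U\to Z$ be a morphism in $\HH(k)$ having a local representative which is smooth at some point. Then $f$ is induced by a unique morphism of varieties $u:U\to Z$. This morphism is separably dominant, and its component in $\Map(U,Z)$ is contractible.
\end{theorem}

\begin{proof}
By Proposition \ref{faithful} and Lemma \ref{glue}, the local representative descends to a separably dominant morphism $u:U\to Z$. We have $[u]=[f]$, since this holds on a covering. By faithfulness, $u$ is the only morphism with this class.

The section $[u]$ defines a subsheaf $\cQ'\subset\cL(Z)|_U$ isomorphic to the final sheaf on $Sm/U$. Let $r:U'\to U$ be smooth. Then $ur$ is separably dominant on every component of $U'$, so it is the only morphism $U'\to Z$ with class $[ur]$. This says that $Z|_U\times_{\cL(Z)|_U}\cQ'$ is the final sheaf on $Sm/U$, whose localisation is contractible. Apply Lemma \ref{fibre} and take sections over $U$. We find that the fibre of
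\[
\Map(U,Z)=(LZ)(U)\longrightarrow\cL(Z)(U)
\]
over $[u]$ is contractible. This fibre is a union of components of $\Map(U,Z)$, and it contains the components of $u$ and of $f$. Hence these components coincide and are contractible.
\end{proof}

\begin{proposition}\label{compose}
Let $f:Y\to X$ be an isomorphism in $\HH(k)$ between smooth varieties. Let $c:X\to Z$ be a separably dominant morphism to a smooth variety which is not separably $\A^1$-uniruled. Then $c\circ f$ is induced by a unique morphism of varieties $Y\to Z$, and this morphism is separably dominant.
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{inverse}. We have $[cvb]=[cqa]$ in $\cL(Z)(T)$. As $qa$ is \'etale, $cqa$ is separably dominant on each component of $T$. Proposition \ref{faithful} gives $cvb=cqa$. By Lemma \ref{smooth}, $cv$ is smooth at some point of $V$. Since $(p,cv)$ is a local representative of $c\circ f$, Theorem \ref{mapping} applies.
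\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rigidity}}]
Suppose first that $X$ and $Y$ are proper and $\A^1$-weakly equivalent. Let $\ell$ be a prime invertible in $k$. The groups $H^i_{\text{\'et}}(X_{\bar k},\mathbb{Z}/\ell)$ depend only on the $\A^1$-homotopy type, and the last non-zero one occurs for $i=2\dim X$. So in all cases $\dim X=\dim Y$.

Let $f:Y\to X$ be an isomorphism in $\HH(k)$. By Proposition \ref{compose} with $c=\id_X$, it is induced by a unique morphism $u:Y\to X$, which is separably dominant and hence generically \'etale.

It follows that $Y$ is not separably $\A^1$-uniruled. Indeed, suppose that $h:U\times\A^1\to Y$ is a separably dominant morphism which is non-constant on the generic line $\A^1_{k(U)}$. Then $uh$ is separably dominant. It is also non-constant on the generic line, because the image of this line meets the locus where $u$ is \'etale. This contradicts the assumption on $X$.

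We can therefore apply Proposition \ref{compose} to $f^{-1}$, and obtain a morphism $u':X\to Y$ inducing it. Then $[uu']=[\id_X]$ and $[u'u]=[\id_Y]$. Proposition \ref{faithful} gives $uu'=\id_X$ and $u'u=\id_Y$.
\end{proof}

\begin{corollary}
Let $X$ be a smooth variety which is not separably $\A^1$-uniruled. The subspace of $\Map(X,X)$ consisting of the equivalences is homotopy equivalent to the discrete group $\Aut_k(X)$.
\end{corollary}

\begin{proof}
Theorem \ref{rigidity} identifies its set of components with $\Aut_k(X)$, and these components are contractible by Theorem \ref{mapping}.
\end{proof}

\begin{example}
Birational projective hyperk\"ahler manifolds are diffeomorphic \cite{huy} and have isomorphic Chow rings \cite{riess}. By Theorem \ref{rigidity} they are $\A^1$-weakly equivalent only if they are isomorphic.
\end{example}

We come to the $h$-cobordism theorem. The morphism to $\A^1$ is not assumed to be smooth, and only one end is used.

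\begin{theorem}\label{hcob}
Let $W\in Sm/k$ and let $t:W\to\A^1$ be proper and surjective. Suppose that $X=W_0$ is a smooth variety which is not separably uniruled, and that the inclusion $i:X\to W$ is an $\A^1$-weak equivalence. Then $W\cong X\times\A^1$ over $\A^1$.
\end{theorem}

\begin{proof}
Constant sheaves are $\A^1$-invariant, so $W$ is connected. It has dimension $\dim X+1$. By Proposition \ref{compose}, the inverse of $i$ in $\HH(k)$ is induced by a morphism $r:W\to X$. Since $[ri]=[\id_X]$, we have $ri=\id_X$. Consider the proper morphism
\[
\rho=(r,t):W\longrightarrow X\times\A^1 .
\]
Its base change to $X\times\{0\}$ is an isomorphism. So $\rho$ is finite over a neighbourhood of $X\times\{0\}$, and by Nakayama's lemma it is a closed immersion over a smaller neighbourhood. As the dimensions agree, $\rho$ is birational.

Suppose that $\rho$ is not an isomorphism. Its target is smooth, so it contracts a prime divisor $E\subset W$ \cite[1.40]{debarre}. Now $\rho$ is an $\A^1$-weak equivalence, because $i$ and $\rho i$ are. Hence $\rho^*$ is bijective on Picard groups, and $E\sim\rho^*D$ for some divisor $D$. Pushing forward gives $D\sim0$, so $E$ is the divisor of a rational function $g$. On $X\times\A^1$ the function $g$ has neither zeros nor poles in codimension one, so it is a unit. Then it is a unit on $W$ as well, which is absurd.
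\end{proof}

We record two consequences for varieties which need not be proper. The first extends the cancellation theorems of Iitaka--Fujita \cite{if} and Dry\l o \cite{drylo}, in the smooth case, from affine spaces to arbitrary $\A^1$-contractible factors. The second concerns the relative $\A^1$-contractibility studied in \cite{dmo}.

\begin{corollary}
Let $X$ and $Y$ be smooth varieties, with $X$ not separably $\A^1$-uniruled.
\begin{enumerate}
\item Suppose that $\dim Y=\dim X$ and that $X\times T\cong Y\times T'$ for some $\A^1$-contractible smooth varieties $T$ and $T'$. Then $X\cong Y$.
\item A smooth morphism $u:Y\to X$ which is an isomorphism in $\HH(k)$ is an isomorphism in $\HH(X)$. In particular all its fibres are $\A^1$-contractible.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) the varieties $X$ and $Y$ are $\A^1$-weakly equivalent, so Theorem \ref{rigidity} applies. For (2), let $\cQ=\cL(X)$, and let $\cQ'\subset\cQ|_X$ be the subsheaf defined by $[\id_X]$. By Proposition \ref{faithful}, the preimages of $\cQ'$ in $Y|_X$ and in $X|_X$ are the sheaves represented by the $X$-schemes $Y$ and $X$. By Lemma \ref{fibre}, the map between their localisations is a base change of the equivalence $(LY)|_X\to(LX)|_X$.
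\end{proof}

\section{Rationally connected fibrations}\label{sec:mrc}

In this section $k$ is algebraically closed of characteristic zero. We apply Proposition \ref{faithful} in case (B).

Let $X$ be a smooth projective variety. Its maximal rationally connected fibration can be represented by a smooth proper surjective morphism $\pi:X^\circ\to Z$ with rationally connected fibres, where $X^\circ\subset X$ is dense open and $Z$ is a smooth variety \cite[IV.5]{kollar}. The base $Z$ is not uniruled \cite[Corollary 1.4]{ghs}, so Condition \ref{cond}(B) holds. Every dominant rational map from $X$ to a non-uniruled variety factors through $\pi$ \cite[IV.5.5]{kollar}. The following is a more precise form of Theorem \ref{mrc intro}.

\begin{theorem}\label{mrc}
Let $X$ and $Y$ be smooth projective varieties, with fibrations $\pi:X^\circ\to Z$ and $\pi':Y^\circ\to Z'$ as above. An isomorphism $f:Y\to X$ in $\HH(k)$ gives a birational map $\psi:Z'\dashrightarrow Z$. If $B$ is a dense open subset of $Z'$ which $\psi$ identifies with an open subset of $Z$, then $\pi'^{-1}(B)$ and $\pi^{-1}(B)$ are isomorphic in $\HH(B)$.
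\end{theorem}

\begin{proof}
We use the notation of Lemma \ref{inverse}.

\textbf{Step 1: the birational map.} The \'etale morphism $qa:T\to X$ is $\pi$-dominant on every component of $T$. By Proposition \ref{faithful}, $vb\approx qa$ on every component. By Lemma \ref{smooth}, $v$ is $\pi$-dominant on some component of $V$. Lemma \ref{glue} shows that this holds on all components, and that $\pi v$ descends to a dominant rational map $Y\dashrightarrow Z$. This map factors through $\pi'$. The same reasoning applies to $f^{-1}$. We obtain dominant rational maps $\psi:Z'\dashrightarrow Z$ and $\psi':Z\dashrightarrow Z'$ with
\[
\pi v=\psi\pi'p,\qquad \pi'w=\psi'\pi q .
\]
On each component of $T$, the morphism $vb$ is $\pi$-dominant and $pb=wa$ is $\pi'$-dominant. So $b$ sends the generic points of $T$ to points at which both $\pi v$ and $\psi\pi'p$ are defined. Therefore
\[
\pi qa=\pi vb=\psi\pi'pb=\psi\pi'wa=\psi\psi'\pi qa .
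\]
Hence $\psi\psi'=\id$, and by symmetry $\psi'\psi=\id$.

\textbf{Step 2: a subsheaf of $\cL(X)|_B$.} Replace $Z$ and $Z'$ by $B$, and $X^\circ$ and $Y^\circ$ by the preimages of $B$. Condition \ref{cond}(B) still holds. The $B$-scheme $X^\circ$ represents a subsheaf of $X|_B$. Let $\cQ_X\subset\cL(X)|_B$ be its image. We claim that
\begin{equation}\label{preimage}
X|_B\times_{\cL(X)|_B}\cQ_X=X^\circ .
\end{equation}
Let $z:U\to B$ be smooth and let $u:U\to X$ satisfy $[u]\in\cQ_X(U)$. We must show that $u$ is a $B$-morphism to $X^\circ$. This is a local question, so we may assume that $U$ is connected and that $[u]=[u']$ for a $B$-morphism $u':U\to X^\circ$. As $\pi u'=z$ is smooth, $u'$ is $\pi$-dominant. Proposition \ref{faithful} gives $u\approx u'$, and Lemma \ref{closed} proves the claim. Define $\cQ_Y\subset\cL(Y)|_B$ in the same way.

\textbf{Step 3: comparison.} By Step 1 and Lemma \ref{closed}, $v$ restricts to a $B$-morphism $p^{-1}(Y^\circ)\to X^\circ$. Any $B$-morphism $U\to Y^\circ$ lifts to $p^{-1}(Y^\circ)$ locally on $U$. Hence $\cL(f)$ maps $\cQ_Y$ into $\cQ_X$. By symmetry it identifies these two subsheaves. Using \eqref{preimage} and Lemma \ref{fibre} we get
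\[
L_B(Y^\circ)\simeq(LY)|_B\times_{\cL(Y)|_B}\cQ_Y\simeq(LX)|_B\times_{\cL(X)|_B}\cQ_X\simeq L_B(X^\circ).\qedhere
\]
\end{proof}

\begin{corollary}
In the situation of Theorem \ref{mrc}, the fibres of $\pi$ and $\pi'$ over any point of $B$ are $\A^1$-weakly equivalent over the residue field of that point. If these fibres have dimension at most one, then $X$ and $Y$ are birational.
\end{corollary}

\begin{proof}
The first assertion follows by base change. For the second, recall that $\dim X=\dim Y$. If the fibres are points, then $X$ and $Y$ are birational to $B$. Otherwise the generic fibres are $\A^1$-weakly equivalent conics over $K=k(B)$.

A smooth scheme $C$ over a field has a rational point if and only if $\cL(C)$ has one, since Nisnevich coverings of a field split. So the two conics acquire points over the same extensions of $K$. In particular each has a point over the function field of the other. Their classes then generate the same subgroup of the Brauer group of $K$ \cite[Theorem 5.4.1]{gs}. These classes have order at most two, so they are equal and the conics are isomorphic.
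\end{proof}

\section{Characterisation of uniruled varieties}\label{sec:char}

In this section $k$ is uncountable and algebraically closed of characteristic zero. We construct non-trivial $\A^1$-$h$-cobordisms in every uniruled birational class, and prove Theorem \ref{characterisation}. A uniruled variety need not contain a Zariski open cylinder. After blowing up, however, it contains a rational curve with a cylindrical Nisnevich neighbourhood, and this is enough.

\begin{lemma}\label{trivial normal}
Let $X$ be a uniruled smooth projective variety of dimension $n\geq2$. There is a composition of blow-ups $X'\to X$ with smooth centres such that $X'$ contains a smooth rational curve with trivial normal bundle.
\end{lemma}

\begin{proof}
Let $F$ be a closed fibre of the fibration $\pi$ of Section \ref{sec:mrc}. It is smooth, projective and rationally connected of dimension $d\geq1$, and its normal bundle is trivial. It contains a smooth rational curve $C$ with $N_{C/F}$ globally generated. For $d=1$ take $C=F$. For $d=2$ the surface $F$ is rational, and we take a line in $\PP^2$ or a general fibre of a ruling. For $d\geq3$ see \cite[IV.3.9]{kollar}. Thus
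\[
N=N_{C/X}\cong\cO(a_1)\oplus\dots\oplus\cO(a_{n-1}),\qquad a_i\geq0 .
\]

We argue by induction on $\sum a_i$. Suppose that $a_1>0$, and fix a point $c\in C$. Choose a subspace $\Lambda\subset T_cX$ of codimension two which maps isomorphically onto the fibre at $c$ of $\bigoplus_{i\geq2}\cO(a_i)$. Write $\Lambda$ as the intersection of two hyperplanes. Let $D$ be the intersection of two general hypersurface sections of large degree passing through $c$ with these tangent hyperplanes. By Bertini's theorem $D$ is smooth of codimension two, $T_cD=\Lambda$ and $D\cap C=\{c\}$.

In suitable formal coordinates $x,y,z_3,\dots,z_n$ at $c$, the curve $C$ is the $x$-axis and $D=\{x=y=0\}$. The strict transform of $C$ in $\Bl_DX$ is cut out by $y/x,z_3,\dots,z_n$. So its normal bundle is
\[
\ker(N\to N_c/\Lambda)\cong\cO(a_1-1)\oplus\cO(a_2)\oplus\dots\oplus\cO(a_{n-1}).\qedhere
\]
\end{proof}

\begin{lemma}\label{cylinder}
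Let $C$ be a smooth rational curve with trivial normal bundle in a smooth projective variety $X$. There are a smooth variety $S$, a closed point $s_0\in S$ and an \'etale morphism $e:S\times\PP^1\to X$ such that $e$ embeds each curve $\{s\}\times\PP^1$, and $e^{-1}(C)=\{s_0\}\times\PP^1$.
\end{lemma}

\begin{proof}
Let $N$ be the normal bundle. Since $H^1(C,N)=0$, the Hilbert scheme of $X$ is smooth at $[C]$, with tangent space $H^0(C,N)$. Near $[C]$ the universal family is a smooth $\PP^1$-fibration. It becomes trivial over a connected \'etale neighbourhood $(S,s_0)$ of $[C]$, and this defines $e$.

The evaluation map $H^0(C,N)\otimes\cO_C\to N$ is an isomorphism, so $e$ is \'etale along $\{s_0\}\times\PP^1$. As $\PP^1$ is proper, $e$ is \'etale after shrinking $S$. Then $\{s_0\}\times\PP^1$ is a section of the separated \'etale morphism $e^{-1}(C)\to C$, so it is open and closed in $e^{-1}(C)$. The rest of $e^{-1}(C)$ has closed image in $S$, and this image does not contain $s_0$. We remove it from $S$.
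\end{proof}

\begin{proposition}\label{moving}
Let $X$ be a smooth projective variety of dimension at least two, and let $C\subset X$ be a smooth rational curve with trivial normal bundle. Let $\gamma:\A^1\to C$ be an open immersion, and let $W$ be the blow-up of $X\times\A^1$ along the graph of $\gamma$. Then for every $a\in k$ the inclusion
\[
W_a=\Bl_{\gamma(a)}X\longrightarrow W
\]
is an $\A^1$-weak equivalence. In particular $W\to\A^1$ is an $\A^1$-$h$-cobordism.
\end{proposition}

\begin{proof}
Take $e$ as in Lemma \ref{cylinder}, with the coordinate on $\PP^1$ chosen so that $\gamma(t)=e(s_0,t)$. Put $V=S\times\PP^1$ and $V^*=(S\setminus\{s_0\})\times\PP^1$. The open subset $X\setminus C$ and the morphism $e:V\to X$ define an elementary distinguished square. Its pull-back along $W\to X$ is the elementary distinguished square
\[
\begin{tikzcd}
V^*\times\A^1 \ar[r] \ar[d] & \widetilde{V} \ar[d]\\
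(X\setminus C)\times\A^1 \ar[r] & W,
\end{tikzcd}
\]
where $\widetilde V$ is the blow-up of $V\times\A^1$ along the curve $\{(s_0,t,t)\}$. The automorphism $(s,x,t)\mapsto(s,x-t,t)$ of $S\times\PP^1\times\A^1$ carries this curve to $\{(s_0,0)\}\times\A^1$. Hence $\widetilde V\cong\Bl_{(s_0,0)}V\times\A^1$ over $\A^1$.

Thus the three corners other than $W$ are all products with $\A^1$. For each of them, the inclusion of the fibre over $a$ is an $\A^1$-weak equivalence. The fibres over $a$ of the four corners again form an elementary distinguished square. Both squares are homotopy push-outs, so $W_a\to W$ is an $\A^1$-weak equivalence.
\end{proof}

To distinguish the fibres we use the following standard fact. Let $\widetilde M\to M$ be the blow-up of a smooth variety along a smooth centre of codimension at least two. A vector field $\xi$ on $\widetilde M$ descends to $M$, since it is defined there outside a subset of codimension two. The descended field is tangent to the centre. Indeed, if $x_1,x_2$ are two of a minimal system of local equations of the centre, then
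\[
\xi(x_2/x_1)=\big(\xi(x_2)-(x_2/x_1)\,\xi(x_1)\big)/x_1
\]
is regular along the exceptional divisor only if $\xi(x_1)$ and $\xi(x_2)$ vanish on the centre.

\begin{theorem}\label{moduli}
Let $X$ be a uniruled smooth projective variety of dimension at least two, and let $m\geq1$. There is a smooth projective family $(X_t)_{t\in\A^m}$ of varieties birational to $X$ with the following properties.
\begin{enumerate}
\item Its restriction to any line parallel to a coordinate axis is an $\A^1$-$h$-cobordism. All its closed fibres are $\A^1$-weakly equivalent.
\item Each closed fibre is isomorphic to at most countably many others.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $X'$ as in Lemma \ref{trivial normal}. It contains $m$ pairwise disjoint smooth rational curves $C_1,\dots,C_m$ with trivial normal bundles. Indeed, given $C_1,\dots,C_j$, apply Lemma \ref{cylinder} to $C_j$ and shrink $S$ so that the image of $e$ misses $C_1,\dots,C_{j-1}$. Then put $C_{j+1}=e(\{s\}\times\PP^1)$ for a closed point $s\neq s_0$.

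Blowing up a point at which some vector field does not vanish lowers the dimension of the space of vector fields. After finitely many such blow-ups away from the $C_i$, we may assume that $H^0(X',T_{X'})=0$.

Choose open immersions $\gamma_i:\A^1\to C_i$. Blow up $X'\times\A^m$ along the $m$ disjoint sections $t\mapsto\gamma_i(t_i)$. The fibre $X_t$ is the blow-up of $X'$ at $\gamma_1(t_1),\dots,\gamma_m(t_m)$. Property (1) follows from Proposition \ref{moving}, applied to $C_i$ in the blow-up of $X'$ at the other $m-1$ points.

Suppose that uncountably many closed fibres are isomorphic to one variety $Y$. The scheme of isomorphisms between $Y\times\A^m$ and our family is a countable union of schemes of finite type over $\A^m$. So one of them has an image of positive dimension. Hence there are a smooth affine curve $D$ and a non-constant morphism $\tau=(\tau_i):D\to\A^m$ over which the family is trivial. After shrinking $D$, choose a nowhere vanishing vector field $\partial$ on it.

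By triviality, $\partial$ lifts to the pulled-back family, which is the blow-up of $X'\times D$ along the graphs of the maps $\gamma_i\tau_i$. The lift descends to a vector field on $X'\times D$ tangent to these graphs. Since $H^0(X',T_{X'})=0$, this field is $(0,\partial)$. So every $\gamma_i\tau_i$ has zero derivative, and $\tau$ is constant. This contradiction proves (2).
\end{proof}

It remains to show that a uniruled variety is not aspherical at its generic point.

\begin{proposition}\label{loop}
Let $X$ be a uniruled smooth projective variety of dimension at least two. There is an \'etale morphism $u:U\to X$ from a smooth variety such that $\pi_1(\Map(U,X),u)\neq1$.
\end{proposition}

\begin{proof}
Lemmas \ref{trivial normal} and \ref{cylinder} give a generically \'etale morphism $e:S\times\PP^1\to X$. Let $U\subset S\times\A^1$ be a dense open subset on which $e$ is \'etale, and put $u=e|_U$. Define
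\[
h:U\times\PP^1\to X,\qquad h((s,a),x)=e(s,a+x).
\]
Let $M$ be an ample line bundle on $X$. Then $h^*M\cong M_0\boxtimes\cO(d)$, for a line bundle $M_0$ on $U$ and an integer $d>0$. The morphism $h$ and the classifying map of $M$ give
\begin{equation}\label{composite}
\Map(U,\PP^1)\longrightarrow\Map(U,X)\longrightarrow\Map(U,B\Gm),
\end{equation}
where the first arrow sends the constant map $0$ to $u$. The fundamental group of the last space is $\cO(U)^\times$ at every base point. On fundamental groups, \eqref{composite} is the $(-d)$-th power of the homomorphism
\[
\theta:\pi_1(\Map(U,\PP^1),0)\longrightarrow\cO(U)^\times
\]
defined by $\cO(-1)$.

The homotopy fibre of the classifying map of $\cO(-1)$ is $\A^2\setminus\{0\}$. By Lemma \ref{localisation}(2) this remains true after localisation. So $\lambda\in k^\times$ lies in the image of $\theta$ as soon as the constant maps $(0,1)$ and $(0,\lambda)$ from $U$ to $\A^2\setminus\{0\}$ are equal in $\HH(k)$. They are equal, since both points are joined to $(1,0)$ by a line avoiding the origin. Choosing $\lambda$ with $\lambda^d\neq1$, we see that \eqref{composite} is non-trivial on fundamental groups.
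\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{characterisation}}]
Uniruledness is a birational property. Hence (1) implies (2) by Theorem \ref{rigidity}, (3) by Theorem \ref{hcob} and (4) by Theorem \ref{mapping}. Suppose conversely that $X$ is uniruled. Theorem \ref{moduli} with $m=1$ gives an $\A^1$-$h$-cobordism whose closed fibres are birational to $X$ and $\A^1$-weakly equivalent to one another. They are not all isomorphic, as $k$ is uncountable. So (2) and (3) fail. Condition (4) fails by Proposition \ref{loop}.
\end{proof}

\begin{question}
In positive characteristic, Theorems \ref{rigidity} and \ref{hcob} apply to all proper varieties which are not separably uniruled, including unirational K3 surfaces. Does Theorem \ref{moduli} hold for all separably uniruled varieties?
\end{question}

\section{Appendix}\label{app}

We collect the facts from motivic homotopy theory used above. Our references are \cite{mv} and \cite[\S 3]{hoyois}. Let $B\in Sm/k$. A \emph{space} over $B$ is a simplicial presheaf on $Sm/B$, considered up to sectionwise weak equivalence. Limits and colimits of spaces are homotopy limits and colimits.

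\begin{definition}
An \emph{elementary distinguished square} is the cartesian square formed by an open immersion $U\to X$ and an \'etale morphism $V\to X$ which is an isomorphism over $(X\setminus U)_{\mathrm{red}}$.
\end{definition}

A space is \emph{motivic} if it is $\A^1$-invariant, is contractible on the empty scheme, and takes elementary distinguished squares to cartesian squares. Examples are the $\A^1$-invariant sheaves of sets and the classifying space $B\Gm$ of line bundles. The inclusion of motivic spaces in spaces has a left adjoint $L_B$, which preserves finite products and turns elementary distinguished squares into push-outs. The homotopy category of motivic spaces is $\HH(B)$. A morphism of base schemes induces a functor between these categories, given on smooth schemes by base change. For $U,X\in Sm/k$ we have $\Map(U,X)=(LX)(U)$, and its set of components is $\Hom_{\HH(k)}(U,X)$.

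Let $a_{\mathrm{Nis}}$ denote Nisnevich sheafification of spaces, and put $\Sing(\cF)(U)=|\cF(U\times\Delta^\bullet)|$, where $\Delta^\bullet$ is the cosimplicial affine space. Then
\begin{equation}\label{formula}
L_B\cF\simeq\varinjlim_n\,(a_{\mathrm{Nis}}\circ\Sing)^n\cF .
\end{equation}
The second part of the next lemma is contained in \cite[Proposition 3.15]{hoyois}.

\begin{lemma}\label{localisation}
Let $B\in Sm/k$.
\begin{enumerate}
\item For a space $\cF$ over $k$ we have $(L\cF)|_B\simeq L_B(\cF|_B)$.
\item Let $\cQ'\to\cQ$ be a morphism of motivic spaces over $B$, and let $\cF\to\cQ$ be any morphism of spaces. Then $L_B(\cF\times_{\cQ}\cQ')\simeq(L_B\cF)\times_{\cQ}\cQ'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{formula} it is enough to check the analogous statements for $a_{\mathrm{Nis}}$, for $\Sing$ and for sequential colimits. For (1), note that the Nisnevich coverings of an object $U$ of $Sm/B$, and the schemes $U\times\Delta^n$, are the same in $Sm/B$ as in $Sm/k$.

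For (2), the functor $a_{\mathrm{Nis}}$ is left exact and fixes $\cQ$ and $\cQ'$. The simplicial objects $\cQ(U\times\Delta^\bullet)$ and $\cQ'(U\times\Delta^\bullet)$ are constant up to equivalence, and colimits of spaces commute with base change. This gives the statement for $\Sing$ and for sequential colimits.
\end{proof}

\end{document}
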